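\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\C{\mathbb C}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cO{{\mathcal O}}
\def\cN{{\mathcal N}}
\def\hh{\widehat{h}}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{propA}{Proposition A}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{problem}{Problem}
\newtheorem*{definition}{Definition}

\begin{document}
\title{Transcendental heights and Lyapunov exponents.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a function field, the canonical heights attached to elliptic curves and to polynomials take rational values.
We show that the canonical height attached to an endomorphism of the projective plane over $\Q(t)$ can take transcendental values.
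We also construct, in each degree, degenerating families of rational maps whose Lyapunov exponent grows at a transcendental rate, and an algebraic family of endomorphisms of the plane for which this rate is irrational.
The families of rational maps are built with a simplified form of Rivera-Letelier's cascade of Misiurewicz bifurcations.
\end{abstract}
\maketitle

\section{Introduction.}
Let $k$ be a field and let $f$ be an endomorphism of $\P^N$ of degree $d \ge 2$, defined over $k(t)$.
The {\it height} $h(P)$ of a point $P \in \P^N(k(t))$ is the largest degree of its coordinates, when these are written as coprime polynomials.
The {\it canonical height} of Call and Silverman~\cite{CS} is
$$
\hh_f(P) = \lim_{n \to \infty} d^{-n} h(f^n(P)).
$$

\subsection{The rationality problem.}
Although it is defined by a limit, this number is rational in the classical cases.
This is so for the N\'eron--Tate height of an elliptic curve and for polynomials in one variable~\cite{In}.
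It is also so for points of $\P^1(\Q(t))$ that lie in the Fatou set at every place~\cite{DM}.
The arithmetic nature of canonical heights over function fields is discussed by Chatzidakis and Hrushovski~\cite{CH}, and DeMarco and Ghioca~\cite{DG} studied the following problem for $N = 1$, in characteristic zero.

\begin{problem}
Is the canonical height of a point over a function field always rational?
If not, can it be transcendental?
\end{problem}

DeMarco and Ghioca found irrational values of {\it local} canonical heights, at points with coordinates in the completion $k((t))$.
These points are not known to be algebraic over $k(t)$.
To our knowledge, no irrational value of $\hh_f$ was known for an endomorphism of a projective space.

\subsection{Transcendental heights.}
Our first result solves the problem in every dimension $N \ge 2$ and in every degree.

\begin{thmA}
Given $d \ge 2$ put $e = d - 1$, and consider the endomorphism
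$$
f[x : y : z] = [x(t x^e + y^e) : y(t y^e + z^e) : z(t z^e + x^e)]
$$
of $\P^2$ over $\Q(t)$.
For every integer $m \ge 4$, the canonical height of $P_m = [1 : t + t^4 : t^m]$ is transcendental.
These heights generate a field of infinite transcendence degree over $\Q$.
When $d \ge 3$, the same is true over $k(t)$ for every field $k$.
\end{thmA}

For example, when $d = 2$ we find
$$
\hh_f(P_4) = 4 + 2^{-5} + 2^{-11} + 2^{-19} + 2^{-34} + 2^{-96} + \ldots
$$
To pass to $\P^N$, raise the additional coordinates to the power $d$ and take them equal to $0$ at $P_m$.

By the specialization theorem of~\cite{CS}, for algebraic numbers $\tau$ whose Weil height tends to infinity, the quotient of $\hh_{f_\tau}(P_m(\tau))$ by that height tends to $\hh_f(P_m)$.
So $\tau \mapsto \hh_{f_\tau}(P_m(\tau))$ is not within bounded distance of the Weil height of a divisor with rational coefficients.
This is in contrast with the theorems of Tate for elliptic curves~\cite{Ta} and of Ingram for polynomials~\cite{In}.

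\subsection{Degenerating Lyapunov exponents.}
A {\it meromorphic family} is a family $f_t$ of endomorphisms of $\P^N(\C)$ of degree $d$, defined for small $t \neq 0$, whose coefficients are meromorphic at $t = 0$.
Denote by $L(f_t)$ the sum of the Lyapunov exponents of the measure of maximal entropy.
The {\it growth rate}
$$
\alpha(f) = \lim_{t \to 0} \frac{L(f_t)}{\log |t|^{-1}}
$$
exists, by DeMarco~\cite{De2} when $N = 1$ and by Favre~\cite{Fa} in general.
Favre identifies it with the Lyapunov exponent of $f$ over the non-Archimedean field $\C((t))$.
When $N = 1$ it is, up to a rational number, the sum of the local canonical heights of the critical points.
Favre and Gauthier proved that it is rational for every meromorphic family of polynomials~\cite{FG}.
This fails for rational maps.

\begin{thmB}
For every $d \ge 2$ there is a meromorphic family of rational maps of degree $d$ whose growth rate is transcendental.
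In fact, uncountably many growth rates occur in each degree.
\end{thmB}

In dimension two rationality fails even for algebraic families.
Recall that $t \mapsto L(f_t)$ is subharmonic, and that $\frac{1}{2\pi}\Delta L(f_t)$ is the {\it bifurcation measure} of the family~\cite{BB}.

\begin{thmC}
The quadratic endomorphisms of $\P^2$ given for $t \in \C^*$ by
$$
f_t(z, w) = \left( t^{-3}(z - t)(tz - 1), \ w^2 + zw \right)
$$
have growth rate $(49 - 4\sqrt{3})/12$.
The total mass of their bifurcation measure is $(73 - 4\sqrt{3})/12$.
\end{thmC}

\subsection{Comparison with the $p$-adic case.}
As in~\cite{DG}, the digits of a local height in base $d$ record the itinerary of an orbit.
So we look for orbits that make longer and longer stays near a fixed point.
The difficulty is to find them over the prescribed field.

Rivera-Letelier met the same difficulty when constructing recurrent critical points over finite extensions of $\Q_p$~\cite{RL}.
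He starts with a critical point that lands on a repelling fixed point.
A small change of parameter sends it along a homoclinic loop and back to the fixed point, and this step is repeated indefinitely.
Each passage near the critical point calls for the extraction of a root, and an admissibility condition keeps these roots in the ground field.

We prove Theorem~B by running this cascade over the field of convergent Laurent series.
This field is not complete, so the successive parameters must also have a common radius of convergence.
We meet both requirements by making all the passages at the same distance from the critical point.

In Theorems~A and~C we let an additional coordinate choose the lengths of the stays.
In Theorem~A the orbit follows a cycle of three saddles.
While the orbit is repelled in one direction it is contracted in the other, and this contraction fixes the length of the next stay.
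In Theorem~C the additional coordinate supplies a sequence of random signs.

\subsection{Remarks.}
We do not settle the rationality problem for $N = 1$ in characteristic zero, and we do not claim that the families in Theorem~B are algebraic.
In positive characteristic irrational heights do occur on $\P^1$, see Section~\ref{positive}.

DeMarco and Okuyama~\cite{DO} used successive perturbations of meromorphic families for another purpose, to show that $L(f_t) - \alpha(f) \log |t|^{-1}$ can be unbounded.
Our quadratic example for Theorem~B is of a type described by Kiwi~\cite{Ki}.
Cycles of saddles with growing stays are classical in real dynamics, see~\cite{ML} and~\cite{Za}, and the map in Theorem~A is modeled on these examples.
Aperiodic itineraries of valuations are also behind the transcendental dynamical degree of Bell, Diller and Jonsson~\cite{BDJ}, where they come from an irrational rotation.

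\section{Preliminaries.}
Let $\cO$ be the ring of germs of holomorphic functions at $t = 0$ and let $K$ be its field of fractions.
A meromorphic family of rational maps is thus an element of $K(z)$.
We write $v$ for the order of vanishing at $t = 0$ of a Laurent series.
For a vector $Z$, we let $v(Z)$ be the least order of its coordinates.

\subsection{Lacunary series.}\label{lacunary}
The following is a classical extension of Liouville's argument.

\begin{lemma}
Let $N_1 < N_2 < \ldots$ be positive integers with $N_{j + 1}/N_j \to \infty$, and let $d \ge 2$ and $r \ge 1$ be integers.
Then the numbers
$$
\xi_i = \sum_{j \equiv i \bmod r} d^{-N_j}, \qquad 1 \le i \le r,
$$
are algebraically independent over $\Q$.
\end{lemma}

\begin{proof}
Otherwise there is a non-zero $Q \in \Z[X_1, \ldots, X_r]$ vanishing at $\xi = (\xi_1, \ldots, \xi_r)$.
Take $Q$ of least total degree $q$, and choose $i$ such that $\partial_i Q$ is not the zero polynomial.
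By minimality $\partial_i Q(\xi) \neq 0$.
For $j \equiv i \bmod r$, let $\xi^{(j)}$ be obtained from $\xi$ by keeping the terms of index less than $j$.
Then $d^{N_j}(\xi - \xi^{(j)})$ tends to the $i$-th basis vector, so
$$
Q(\xi^{(j)}) = - d^{-N_j} \left( \partial_i Q(\xi) + o(1) \right).
$$
Hence the integers $d^{q N_{j - 1}} Q(\xi^{(j)})$ are eventually non-zero and tend to~$0$, which is absurd.
\end{proof}

\section{Escape rates.}
Let $R \in K(z)$ have degree $d \ge 2$.
Fix a {\it lift} $F$ of $R$, that is, a pair of coprime homogeneous polynomials of degree $d$ in $K[X, Y]$ that represents $R$.
For $z \in \P^1(K)$ with homogeneous coordinates $Z \in K^2$ put
$$
\sigma(z) = v(F(Z)) - d \, v(Z).
$$
This integer does not depend on the choice of $Z$.
For small $t \neq 0$ the {\it escape rate} of $F_t$ is the function $G_t = \lim_{n \to \infty} d^{-n} \log \| F_t^n \|$ on $\C^2 \setminus \{ 0 \}$.
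The two lemmas of this section are known, compare~\cite{De2} and~\cite{DG}.

\subsection{}\label{escape}
\begin{lemma}
The function $\sigma$ is bounded, and for $z$ and $Z$ as above
$$
\lim_{t \to 0} \frac{G_t(Z(t))}{\log |t|^{-1}}
=
- v(Z) - \sum_{n \ge 0} \sigma(R^n(z)) \, d^{-n - 1}.
$$
\end{lemma}

\begin{proof}
The coefficients of $F$ and the inverse of its resultant are meromorphic at $0$.
So there is $C > 0$ such that for all small $t \neq 0$ and all $W \in \C^2$,
$$
|t|^C \| W \|^d \le \| F_t(W) \| \le |t|^{-C} \| W \|^d.
$$
It follows that $|\sigma| \le C$, and that
$$
\left| G_t - d^{-n} \log \| F_t^n \| \right| \le C d^{-n} \log |t|^{-1}.
$$
For fixed $n$, the quotient of $d^{-n} \log \| F_t^n(Z(t)) \|$ by $\log |t|^{-1}$ tends to
$$
- d^{-n} v(F^n(Z)) = - v(Z) - \sum_{0 \le j < n} \sigma(R^j(z)) \, d^{-j - 1}
$$
as $t \to 0$.
It remains to let $n \to \infty$.
\end{proof}

\subsection{}\label{lyapunov}
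\begin{lemma}
Suppose that the critical points $c_1, \ldots, c_{2d - 2}$ of $R$, listed with multiplicity, belong to $\P^1(K)$.
Then
$$
\alpha(R) + \sum_{j = 1}^{2d - 2} \sum_{n \ge 0} \sigma(R^n(c_j)) \, d^{-n - 1} \in \Q.
$$
\end{lemma}

\begin{proof}
Choose homogeneous coordinates $C_j \in K^2$ for $c_j$, in such a way that $\det DF(Z) = \prod_j C_j \wedge Z$.
DeMarco's formula~\cite{De1} reads
$$
L(R_t) = - \log d + \sum_j G_t(C_j(t)) - \tfrac{2}{d} \log |\Res (F_t)|.
$$
Divide by $\log |t|^{-1}$ and apply Lemma~\ref{escape}.
The expression in the statement is then equal to $\frac{2}{d} v(\Res (F)) - \sum_j v(C_j)$.
\end{proof}

\section{Misiurewicz cascades.}\label{cascades}
Put
$$
S = \{ s \in \C \mid |s - 1| \le 1/2 \}
\ \mbox{ and } \
D = \{ w \in \C \mid |w| \le 2 \}.
$$
A function of $(t, s, w)$ is {\it regular} if it is holomorphic on a neighborhood of $\{ 0 \} \times S \times D$.
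We use the implicit function theorem in the following form.
Suppose that a holomorphic equation $\Phi(t, s, w, y) = 0$ has for $t = 0$ a simple root $y$, depending holomorphically on $(s, w)$ near $S \times D$.
Then this root extends to a regular solution.

\subsection{Admissible loops.}
We consider families $R = R_{t, s}$ of rational maps, given by a lift whose coefficients are regular functions of $(t, s)$.
We assume that for small $t \neq 0$ and for $s \in S$ the degree is $d$ and the point $1$ is critical.
Substituting for $s$ an element of $\cO$ whose value at $0$ is $1$, we obtain a meromorphic family.
We often omit $t$ and $s$ from the notation.

\begin{definition}
An {\bf admissible loop} of type $(\ell, m)$ for $R$ is a pair of regular functions $h_0, h_1$ with the following properties.
\begin{enumerate}
\item[(L1)] $R^\ell(1) = s$.
\item[(L2)] $R(h_0(w)) = w$ and $R^m(h_1(w)) = w$.
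\item[(L3)] For $t = 0$ we have $h_0 \equiv 0$ and $h_1 \equiv 1$.
\end{enumerate}
\end{definition}

Thus $h_0$ is the inverse branch at a repelling fixed point close to $0$, and $h_1$ leads back from there to the vicinity of the critical point.
Theorem~B will be deduced from the following proposition, which is proved in Section~\ref{proof of A}.

\begin{propA}
Suppose that $R$ has an admissible loop, and let $\{ \omega_j \}_{j \ge 0}$ be a sequence in $\{ 0, 1 \}$ with $\omega_0 = 1$.
Then there are $z_0, z_1, \ldots \in \cO$ such that, for the parameter $s = z_0$ and for every $j \ge 0$,
$$
z_j(0) = \omega_j
\ \mbox{ and } \
z_j = h_{\omega_j}(z_{j + 1}).
$$
\end{propA}

For this parameter $R^{T_j}(1) = z_j$, where $T_0 = \ell$ and where $T_{j + 1} - T_j$ is equal to $1$ if $\omega_j = 0$ and to $m$ if $\omega_j = 1$.
We call
$$
\cN = \{ 0 \} \cup \{ T_j \mid \omega_j = 1 \}
$$
the set of {\it return times}.

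\subsection{}\label{examples}
\begin{lemma}
For every $d \ge 2$ there is a family of degree $d$ with an admissible loop of type $(\ell, m)$, where $\ell \le 3$ and $m \le 4$, such that for each parameter given by Proposition~A the following properties hold.
\begin{enumerate}
\item[1.]
All critical points belong to $\P^1(K)$.
For every critical point $c \neq 1$ the sequence $\sigma(R^n(c))$ is eventually periodic.
\item[2.]
For some integer $\sigma_*$ we have $\sigma(R^n(1)) = \sigma_* - 2$ if $n \in \cN$, and $\sigma(R^n(1)) = \sigma_*$ otherwise.
\end{enumerate}
\end{lemma}

The families are constructed in \S\ref{higher degree} and \S\ref{degree two}.

\subsection*{Proof of Theorem~B}
Let $n_1 < n_2 < \ldots$ be integers with $n_1 \ge 7$ and $n_{i + 1} - n_i \ge 4$.
Take the family given by Lemma~\ref{examples}.
Since $\ell \le 3$ and $m \le 4$, we can choose $\{ \omega_j \}$ so that $\cN = \{ 0, \ell, n_1, n_2, \ldots \}$.
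Let $R \in K(z)$ be the meromorphic family given by Proposition~A, and let $\kappa \ge 1$ be the multiplicity of its critical point $1$.
Lemmas~\ref{lyapunov} and~\ref{examples} give
$$
\alpha(R) - \frac{2 \kappa}{d} \sum_{i \ge 1} d^{-n_i} \in \Q.
$$
Distinct sequences have distinct sums, so we obtain uncountably many growth rates.
For $n_i = (i + 3)!$ the growth rate is transcendental, by Lemma~\ref{lacunary} with $r = 1$.
\hfill $\square$

\subsection{Degree at least three.}\label{higher degree}
We add a pole to the polynomial family of~\cite{RL}.
Put $e = d - 1 \ge 2$ and
$$
R(z) = s - \frac{z (z - 1)^e}{t^e (z - t^2)},
$$
with the lift
$$
F(X, Y) = \left( s t^e (X - t^2 Y) Y^e - X (X - Y)^e, \ t^e (X - t^2 Y) Y^e \right).
$$
Property (L1) holds with $\ell = 1$.
We have
$$
R(t^{e + 2} y) = s + \frac{y (t^{e + 2} y - 1)^e}{1 - t^e y}
\ \mbox{ and } \
R(1 + t y) = s - \frac{y^e (1 + t y)}{1 + t y - t^2}.
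$$
For $t = 0$ the equation $R(t^{e + 2} y) = w$ becomes $s + (-1)^e y = w$.
So it has a regular solution $y$, and we put $h_0 = t^{e + 2} y$.
For $t = 0$ the equation $R(1 + t y) = h_0(w)$ becomes $y^e = s$, of which the principal value of $s^{1/e}$ is a simple root.
So it also has a regular solution $y$, and we put $h_1 = 1 + t y$.
This is an admissible loop of type $(1, 2)$.

Fix a parameter given by Proposition~A.
The critical points other than $1$ and $\infty$ are the points $t y$ with
$$
e y^2 - (e + 1) t y + 1 = 0.
$$
Both roots $y$ are units of $\cO$, and the corresponding critical values have order $-e$.
If $v(z) < 0$, then $v(R(z)) = e v(z) - e < 0$.
Moreover in this case the first coordinate of $F(1, 1/z)$ is a unit, so $\sigma(z) = 0$.
As $\infty$ is fixed, this proves part~1 of Lemma~\ref{examples}.

When $z$ and $R(z)$ belong to $\cO$, the identity $F(z, 1) = t^e (z - t^2) \cdot (R(z), 1)$ gives
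$$
\sigma(z) = e + v(z - t^2).
$$
At a return time the orbit of $1$ is in $1 + t \cO$, so $\sigma = e$.
At any other time it is at a value of $h_0$, which lies in $t^{e + 2} \cO$, so $\sigma = e + 2$.
This proves part~2.

\subsection{Degree two.}\label{degree two}
For a function $\lambda$ of $(t, s)$ to be chosen below, put
$$
R(z) = \frac{1}{t} - \lambda \frac{(z - 1)^2}{z},
\qquad
F(X, Y) = \left( XY - t \lambda (X - Y)^2, \ t XY \right).
$$
The critical points are $1$ and $-1$.
Let $y = \eta(t, \lambda, x)$ be the holomorphic solution of
$$
1 - \lambda (1 - t y)^2 / y = x
$$
that is defined near $(0, 1, 0)$ and takes the value $1$ at that point.
Then $\partial_x \eta(0, 1, 0) = 1$ and $R(t \eta(t, \lambda, t w)) = w$.
We let $\lambda$ be the regular solution of
$$
1 - \lambda (1 - t)^2 = t^2 \eta(t, \lambda, t s)
$$
that is equal to $1$ for $t = 0$, and we put $h_0(w) = t \eta(t, \lambda, t w)$.
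The equation for $\lambda$ says that $R(1/t) = h_0(s)$.
Since $R(1) = 1/t$, property (L1) holds with $\ell = 3$.
Computing $R(1/t - x) - R(1/t)$ we find
\begin{equation}\label{second iterate}
R^2(z) = h_0(s) + \lambda x \left( 1 - \frac{t^2}{1 - t x} \right),
\ \mbox{ where } \
x = \lambda \frac{(z - 1)^2}{z}.
\end{equation}
On the other hand
$$
h_0(h_0(w)) - h_0(s) = t^2 (h_0(w) - s) U,
$$
where $U$ is regular and equal to $1$ for $t = 0$.
Consider the equation $R^2(1 + t y) = h_0(h_0(w))$.
Subtracting $h_0(s)$ and dividing by $t^2$ we obtain a holomorphic equation, which for $t = 0$ becomes $y^2 = -s$.
The simple root $i \sqrt{s}$ extends to a regular solution $y$, and we put $h_1 = 1 + t y$.
This is an admissible loop of type $(3, 4)$.

Fix a parameter given by Proposition~A.
If $z$ is a unit of $\cO$, then $\sigma(z) = 0$ and $v(R(z)) = -1$.
If $v(z) = \pm 1$ and $R(z) \in \cO$, then the identity $F(z, 1) = t z \cdot (R(z), 1)$ gives $\sigma(z) = 2$.

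Suppose that $z \in \cO$ and that $z(0)$ is real and negative.
By~\eqref{second iterate} the point $R^2(z)$ is in $\cO$, and its value at $0$ is $(z(0) - 1)^2 / z(0) < 0$.
So along the orbit of $-1$ the function $\sigma$ alternates between $0$ and $2$.
This proves part~1 of Lemma~\ref{examples}.

At a return time the orbit of $1$ is at a unit.
One step later it is at a point of order $-1$ whose image is in $\cO$.
At any other time it is at a value of $h_0$, which has order $1$ and whose image is in $\cO$.
So part~2 holds with $\sigma_* = 2$.

\section{Proof of Proposition~A.}\label{proof of A}

\noindent
{\bf A.}
By (L3) the functions $h_0$ and $h_1 - 1$ are divisible by $t$.
So there is $\tau > 0$ such that on $\{ |t| \le \tau \} \times S \times D$ we have
$$
|h_i - i| \le 1/4, \quad |\partial_s h_i| \le 1/4, \quad |\partial_w h_i| \le 1/4,
\ \mbox{ for } i = 0, 1.
$$
In particular $h_0$ is a contraction of $D$.
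Its fixed point $a = a(t, s)$ is holomorphic, and for $t \neq 0$ it is a repelling fixed point of $R$.

For $0 \le j \le n$ define functions of $(t, s)$ with values in $D$ by
$$
H_{n, n} = a
\ \mbox{ and, for } j < n, \
H_{j, n} = h_{\omega_j}(H_{j + 1, n}).
$$
Since $\frac14 + \frac14 \cdot \frac13 = \frac13$, the function $a$ and all the functions $H_{j, n}$ are $\frac13$-Lipschitz in $s$.
Since the diameter of $D$ is $4$, we also have
\begin{equation}\label{cauchy}
|H_{j, n + 1} - H_{j, n}| \le 4^{1 + j - n}.
\end{equation}

\medskip\noindent
{\bf B.}
Let $n \ge 1$.
As $\omega_0 = 1$, for $|t| \le \tau$ the map $s \mapsto H_{0, n}(t, s)$ is a contraction of $S$ into $\{ |s - 1| \le 1/4 \}$.
Its fixed point $s_n(t)$ is a uniform limit of iterates, so it is holomorphic on $\{ |t| < \tau \}$.
By (L1) and (L2), for the parameter $s_n$ the critical point $1$ follows the itinerary $\omega_0, \ldots, \omega_{n - 1}$ and then lands on $a$.
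These are the Misiurewicz parameters of the cascade.

\medskip\noindent
{\bf C.}
From~\eqref{cauchy} we get $|s_{n + 1} - s_n| \le \frac13 |s_{n + 1} - s_n| + 4^{1 - n}$.
So $s_n$ converges uniformly on $\{ |t| < \tau \}$ to a holomorphic function $s$.
Again by~\eqref{cauchy}, for each $j$ the functions $H_{j, n}(t, s(t))$ converge uniformly to a holomorphic function $z_j$ as $n \to \infty$.
Passing to the limit in the definitions of $s_n$ and $H_{j, n}$ we obtain $z_0 = s$ and $z_j = h_{\omega_j}(z_{j + 1})$.
Finally $z_j(0) = \omega_j$ by (L3).
\hfill $\square$

\section{Heteroclinic cascades. Proof of Theorem~A.}
Let $k = \Q$, or let $k$ be any field if $d \ge 3$, and put
$$
F(x, y, z) = \left( x(t x^e + y^e), \ y(t y^e + z^e), \ z(t z^e + x^e) \right).
$$
In parts~A and~B we reduce the computation of the height to the place $t = 0$.
In part~C we follow the orbit around the coordinate triangle, in part~D we estimate its stays near the vertices, and in part~E we conclude.

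\medskip\noindent
{\bf A.}
Give $t$ a non-zero value $\tau$ in an extension of $k$, and suppose that $F(x, y, z) = 0$ with $(x, y, z) \neq 0$.
If $x = 0$, the third coordinate of $F$ gives $z = 0$ and then the second gives $y = 0$.
By cyclic symmetry we conclude that $xyz \neq 0$.
Hence $y^e = - \tau x^e$, $z^e = - \tau y^e$ and $x^e = - \tau z^e$, so $\tau^3 = -1$.
In particular $f$ is an endomorphism over $k(t)$.

\medskip\noindent
{\bf B.}
Fix $m \ge 4$ and define triples of polynomials by
$$
Z_0 = (1, t + t^4, t^m),
\quad
\sigma_n = v(F(Z_n)),
\quad
Z_{n + 1} = t^{- \sigma_n} F(Z_n).
$$
By construction $Z_n(0) \neq 0$.
By induction the second coordinate of $Z_n$ is divisible by $1 + t^3$, so it vanishes whenever $\tau^3 = -1$.
Part~A then shows, again by induction, that $Z_n(\tau) \neq 0$ for every $\tau \neq 0$.
So the coordinates of $Z_n$ are coprime, and their largest degree $\delta_n$ is the height of $f^n(P_m)$.

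If a coordinate $x$ of $Z_n$ has degree $\delta_n$, then $t x^d$ has degree $d \delta_n + 1$, while the other term of the corresponding coordinate of $F(Z_n)$ has degree at most $d \delta_n$.
Therefore $\delta_{n + 1} = d \delta_n + 1 - \sigma_n$.
As $\delta_0 = m$, we get
\begin{equation}\label{height}
\hh_f(P_m) = m + \sum_{n \ge 0} (1 - \sigma_n) \, d^{-n - 1}.
\end{equation}

\medskip\noindent
{\bf C.}
No cancellation of lowest order terms occurs in $F(Z_n)$.
For $k = \Q$ this is because all coefficients are non-negative.
For $d \ge 3$ it is because the orders of $t x^e$ and $y^e$ differ modulo $e$, and likewise in the other coordinates.
So if $(a, b, c)$ are the orders of the coordinates of $Z_n$, those of $F(Z_n)$ are
$$
\left( a + \min \{ 1 + ea, eb \}, \ b + \min \{ 1 + eb, ec \}, \ c + \min \{ 1 + ec, ea \} \right).
$$
This rule commutes with cyclic permutations.
For $b, c \ge 1$ it gives the following transitions from $Z_n$ to $Z_{n + 1}$:
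\begin{align*}
(0, b, c) & \mapsto (0, \ b + \min \{ eb, ec - 1 \}, \ c - 1), && \mbox{with } \sigma_n = 1, \\
(0, b, 0) & \mapsto (1, b, 0), && \mbox{with } \sigma_n = 0.
\end{align*}
Note that $(1, b, 0)$ is a cyclic permutation of $(0, 1, b)$.
Put $\varphi(m) = b_m$, where
$$
b_0 = 1
\ \mbox{ and } \
b_{j + 1} = b_j + \min \{ e b_j, \ e(m - j) - 1 \}
\ \mbox{ for } 0 \le j < m.
$$
The orders of $Z_0$ are $(0, 1, m)$.
After $m$ steps with $\sigma_n = 1$ and one step with $\sigma_n = 0$ we reach a cyclic permutation of $(0, 1, \varphi(m))$, and the process starts again.
So~\eqref{height} becomes
\begin{equation}\label{series}
\hh_f(P_m) = m + \sum_{j \ge 1} d^{-n_j},
\ \mbox{ where } \
n_j = \sum_{0 \le i < j} \left( \varphi^i(m) + 1 \right).
\end{equation}

\medskip\noindent
{\bf D.}
We claim that
\begin{equation}\label{growth}
m^2 / 4 < \varphi(m) \le e m^2.
\end{equation}
The upper bound follows from $b_{j + 1} - b_j \le em - 1$.
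For $j \le m - 2$ we have $b_{j + 1} - b_j \ge 1$, so $b_j \ge j + 1$ for $j \le m - 1$.
Therefore
$$
\varphi(m) \ge 1 + \sum_{0 \le j < m} \min \{ j + 1, \ m - j - 1 \} = 1 + \lfloor m^2 / 4 \rfloor,
$$
which gives the lower bound.

\medskip\noindent
{\bf E.}
Since $m \ge 4$, by~\eqref{growth} the sequence $\varphi^i(m)$ is strictly increasing and $\varphi^{i + 1}(m) / \varphi^i(m) \to \infty$.
Hence $n_{j + 1} / n_j \to \infty$, and $\hh_f(P_m)$ is transcendental by~\eqref{series} and Lemma~\ref{lacunary}.

It remains to find, for each $r \ge 1$, a set of $r$ algebraically independent heights.
Put $A = 8e$ and define
$$
m_i = A^{r + i} \ \mbox{ for } 1 \le i \le r,
\qquad
m_{j + r} = \varphi(m_j) \ \mbox{ for } j \ge 1.
$$
By~\eqref{growth} the ratios $\rho_j = m_{j + 1} / m_j$ satisfy $\rho_j \ge A$ for $j \le r$, and $\rho_{j + r} \ge \rho_j^2 / (4e)$ for all $j$.
By induction $\rho_j \ge A$ and $\rho_{j + r} \ge 2 \rho_j$, so $\rho_j \to \infty$.
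Let $N_j$ be the sum of the numbers $m_i + 1$ over those $i \le j$ that are congruent to $j$ modulo $r$.
Then $m_j \le N_j \le 2 m_j$, so $N_j$ is strictly increasing and $N_{j + 1} / N_j \to \infty$.
By~\eqref{series}, for $1 \le i \le r$ we have
$$
\hh_f(P_{m_i}) = m_i + \sum_{j \equiv i \bmod r} d^{-N_j}.
$$
These numbers are algebraically independent by Lemma~\ref{lacunary}.
\hfill $\square$

\section{Random cascades. Proof of Theorem~C.}
Put $p_t(z) = t^{-3} (z - t)(tz - 1)$ and let $\mu_t$ be the measure of maximal entropy of $p_t$.
The quadratic part $(t^{-2} z^2, w^2 + zw)$ of $f_t$ vanishes only at the origin, so $f_t$ extends to $\P^2$ for every $t \neq 0$.
For $z$ in the Julia set of $p_t$ write
$$
(z_n, w_n) = f_t^n(z, -z/2)
\ \mbox{ and } \
\Gamma_t(z) = \lim_{n \to \infty} 2^{-n} \log^+ |w_n|.
$$
Since $-z/2$ is the critical point of $w \mapsto w^2 + zw$, Jonsson's formula for the exponents of a polynomial skew product~\cite{Jo} reads
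\begin{equation}\label{jonsson}
L(f_t) = L(p_t) + \log 2 + \int \Gamma_t \, d \mu_t.
\end{equation}

\medskip\noindent
{\bf A.}
We have
\begin{align*}
t \, p_t \left( t (1 + t y) \right) & = y (t^2 + t^3 y - 1), \\
t \, p_t \left( t^{-1} (1 + t^3 y) \right) & = y (1 + t^3 y - t^2).
\end{align*}
So for small $t$ the polynomial $p_t$ has two inverse branches on the disk $\{ |tz| \le 2 \}$.
They have the form $t^{\pm 1}(1 + t \psi_\pm(t, tz))$, where $\psi_\pm$ is holomorphic near $\{ 0 \} \times D$.
They are contractions of this disk, with disjoint images on which $|p_t'|$ is comparable to $|t|^{-3}$.
It follows that
$$
L(p_t) = 3 \log |t|^{-1} + O(1),
$$
and that the Julia set of $p_t$ is a Cantor set $\{ z_\omega(t) \}$, indexed by the sequences $\omega = \{ \omega_n \}_{n \ge 0}$ in $\{ 1, -1 \}$.
On it $p_t$ acts as the shift, and $\mu_t$ makes the $\omega_n$ independent and uniformly distributed.
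For each $\omega$ the function $t z_\omega(t)$ is a uniform limit of holomorphic functions on a disk about $0$.
So $z_\omega \in K$, and in fact $z_\omega \in t^{\omega_0} (1 + t \cO)$.

\medskip\noindent
{\bf B.}
Fix $\omega$, take $z = z_\omega$ and put $v_n = v(w_n)$.
The series $w_1 = - z_\omega^2 / 4$ has order $v_1 = 2 \omega_0$ and leading coefficient $-1/4$.
Suppose that the leading coefficient $u$ of $w_n$ is real, non-zero and at least $-1/4$.
Then that of $w_{n + 1} = w_n (w_n + z_n)$ is $u^2$, $u(u + 1)$ or $u$, according as $v_n$ is less than, equal to or greater than $\omega_n$.
Each of these is again real, non-zero and at least $-1/4$.
So no cancellation occurs, and
\begin{equation}\label{walk}
v_{n + 1} = v_n + \min \{ v_n, \omega_n \}
\ \mbox{ for } n \ge 1.
\end{equation}

Treating separately the cases $|tw| \ge 4$ and $|tw| < 4$, we find $C > 0$ such that for small $t$, for $|tz| \le 2$ and for all $w \in \C$,
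$$
\left| \log^+ |w^2 + zw| - 2 \log^+ |w| \right| \le C \log |t|^{-1}.
$$
Hence $\left| \Gamma_t - 2^{-n} \log^+ |w_n| \right| \le C 2^{-n} \log |t|^{-1}$.
As in Lemma~\ref{escape}, it follows that the quotient $\Gamma_t(z_\omega(t)) / \log |t|^{-1}$ is uniformly bounded, and that as $t \to 0$ it tends to
$$
g(\omega) = \lim_{n \to \infty} 2^{-n} \max \{ 0, - v_n \}.
$$
By~\eqref{jonsson} and dominated convergence, $\alpha(f) - 3$ is the expected value of~$g$.

\medskip\noindent
{\bf C.}
Given $j \in \Z$, let $V_n$ be the random walk that starts at $V_0 = j$ and moves by the rule~\eqref{walk}.
Let $\gamma(j)$ be the expected value of $\lim 2^{-n} \max \{ 0, - V_n \}$.
Once the walk is negative it doubles at each step, so $\gamma(j) = -j$ for $j \le -1$.
A walk that starts at $j \ge 0$ can only become negative by reaching $-1$, so $0 \le \gamma(j) \le 1$ for such $j$.
Conditioning on the first step we obtain
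$$
4 \gamma(0) = \gamma(0) + 1
\ \mbox{ and } \
4 \gamma(j) = \gamma(j + 1) + \gamma(j - 1) \ \mbox{ for } j \ge 1.
$$
The only bounded solution is $\gamma(j) = (2 - \sqrt{3})^j / 3$, for $j \ge 0$.
As $v_1 = 2 \omega_0$ is independent of $\omega_1, \omega_2, \ldots$, we conclude that
$$
\alpha(f) = 3 + \frac{\gamma(2) + \gamma(-2)}{4} = \frac{49 - 4 \sqrt{3}}{12}.
$$

\medskip\noindent
{\bf D.}
Now let $t \to \infty$.
In the coordinate $x = z / t^2$ the polynomial $p_t$ becomes $(x - t^{-1})(x - t^{-3})$, which tends to $x^2$.
So $L(p_t)$ is bounded and the Julia set of $p_t$ lies in $\{ |t|^2 / 2 \le |z| \le 2 |t|^2 \}$.
There $|w_1|$ is comparable to $|t|^4$, and for $n \ge 1$ the quotient $|w_{n + 1}| / |w_n|^2$ lies between $1/2$ and $2$.
So~\eqref{jonsson} gives $L(f_t) = 2 \log |t| + O(1)$.

The mean of $L(f_t)$ over $\{ |t| = r \}$ is therefore a convex function of $\log r$ whose slopes at the two ends are $- \alpha(f)$ and $2$.
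By Jensen's formula the mass of the bifurcation measure is $\alpha(f) + 2$.
\hfill $\square$

\section{The line in positive characteristic.}\label{positive}
Over a finite constant field no cascade is needed to obtain an irrational height, because the Julia set can contain every power series.
We add poles to the analogue of the polynomial $(z^p - z)/p$ studied in~\cite{WS}.

\begin{proposition}
Let $p$ be a prime number and consider, over $\F_p(t)$,
$$
B(z) = \prod_{j = 1}^{p - 1} \left( (z - j)^2 - t \right)^j
\ \mbox{ and } \
R(z) = \frac{z^p - z}{t} + \frac{t^p}{B(z)}.
$$
Then $\hh_R(t^2)$ is irrational.
\end{proposition}

\begin{proof}
The degree of $R$ is $d = p^2$.
The {\it digit} of $z \in \F_p[[t]]$ is its constant term, viewed as an integer $j \in \{ 0, \ldots, p - 1 \}$.
We have $v(B(z)) = j$, so $R$ maps $\F_p[[t]]$ to itself.
If $z \neq z'$ have the same digit, then comparing factor by factor we get $B(z) / B(z') \in 1 + (z - z') \F_p[[t]]$, and hence
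$$
v(R(z) - R(z')) = v(z - z') - 1.
$$
So a point of $\F_p[[t]]$ is determined by the digits of its orbit.

Write $R^n(t^2) = X_n / Y_n$ in lowest terms and let $j_n$ be its digit.
The numbers $\epsilon_n = \deg X_n - \deg Y_n$ satisfy $\epsilon_0 = 2$ and $\epsilon_{n + 1} = p \epsilon_n - 1 > \epsilon_n$.
So $t^2$ is not preperiodic, and $\{ j_n \}$ is not eventually periodic.

Let $F$ be the homogenization of $((z^p - z) B(z) + t^{p + 1}, \, t B(z))$.
It has no non-trivial zero for any non-zero value of $t$.
So the greatest common divisor of the coordinates of $F(X_n, Y_n)$ is a power of $t$, and since $v(Y_n) = v(Y_{n + 1}) = 0$ it is $t^{1 + j_n}$.
The first coordinate has degree $d \deg X_n$, so $\deg X_{n + 1} = d \deg X_n - 1 - j_n$.
Therefore
$$
\hh_R(t^2) = 2 - \frac{1}{d - 1} - \sum_{n \ge 0} j_n d^{-n - 1}.
$$
The last sum is an expansion in base $d$ that is not eventually periodic.
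\end{proof}

\end{document}
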